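\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\pom}{\partial\Omega}
\newcommand{\bom}{\overline\Omega}
\newcommand{\bU}{\overline U}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Optimal transport with a boundary reservoir]
{Global regularity for optimal transport\\ with a boundary reservoir}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the optimal transport problem of Figalli and Gigli, in which the boundary of a
domain $\Om\subset\R^n$ can absorb and supply mass. For every bounded $C^3$ domain, convex or not,
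and all positive H\"older continuous densities, we prove that the optimal map is Lipschitz on $\bom$.
It is a $C^1$ diffeomorphism between the closed active regions, whose free boundaries are $C^1$
and meet $\pom$ tangentially. These conclusions are optimal, even for analytic data on a ball.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the regularity of solutions to the transport problem
\begin{equation}\label{cost}
\text{minimise}\quad \int_{\bom\times\bom}|x-y|^2\,d\gamma(x,y)
\end{equation}
among nonnegative measures $\gamma$ on $\bom\times\bom$ satisfying
\begin{equation}\label{marg}
\gamma(E\times\bom)=\int_E f,\qquad \gamma(\bom\times E)=\int_E g
\qquad\text{for all Borel sets }E\subset\Om .
\end{equation}
Here $\Om$ is a bounded domain in $\R^n$, $n\ge2$, and $f,g$ are positive functions.
The marginals are not prescribed on $\pom$. Thus the boundary is a reservoir, and the masses of $f$ and $g$ need not agree.

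Problem \eqref{cost}, \eqref{marg} was introduced by Figalli and Gigli \cite{FG}.
Its minimum is the square of their distance $Wb_2$, for which the heat equation with constant Dirichlet data is a gradient flow.
This distance and its variants are a basic tool for diffusion equations with Dirichlet conditions \cite{KKS,Mo,Q},
and also appear in topological data analysis \cite{DL}.
By \cite{FG}, the mass $f$ is moved by the gradient of a convex function $u$, and $g$ is moved back by the gradient of its Legendre transform $v$.
Write
\[
q(x)=\tfrac12|x|^2,\qquad d(x)=\dist(x,\R^n\setminus\Om),\qquad h=q-\tfrac12d^2 .
\]
As we recall in \S\ref{s2}, the potential $u$ solves the obstacle problem
\begin{equation}\label{MA}
\det D^2u=\frac{f}{g(Du)}\,\chi_{\{u>h\}},\quad u\ge h\quad\text{in }\Om,\qquad u=q\quad\text{on }\pom .
\end{equation}
The sets $U=\{u>h\}$ and $U^*=\{v>h\}$ are the \emph{active regions}.
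The mass in $\Om\setminus U$ goes to the nearest boundary point, and the mass in $\Om\setminus U^*$ comes from it.
We call $\p U\cap\Om$ and $\p U^*\cap\Om$ the \emph{free boundaries}.

For transport without a reservoir \cite{Br}, the regularity theory rests on convexity.
Caffarelli \cite{C92} proved interior regularity for convex targets, and showed that the map can be discontinuous otherwise.
See \cite{DF,CLLLW} for the size of the singular set.
The global theory goes back to \cite{C96,D,U}, and was recently extended to general convex domains by Collins and Tong \cite{CT}.
Convexity is also assumed in the regularity theory of optimal partial transport \cite{CM,F10,CLW},
where the map can fail to be Lipschitz even for smooth densities \cite{CLXW}.
For the reservoir problem, to our knowledge, even the continuity of the optimal map has remained open, including when $\Om$ is a ball.

Known results on Monge--Amp\`ere obstacle problems do not cover \eqref{MA}.
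They concern strictly convex obstacles \cite{Lee} or the zero obstacle \cite{Sa05,HTW}.
For the latter, Han and Huang \cite{HH} have recently studied contact with the fixed boundary.
The obstacle $h$ is instead affine along each normal to $\pom$, is singular inside $\Om$, and agrees with the boundary data.
Moreover, the Dirichlet problem on a non-convex domain normally requires a subsolution \cite{Gu}, and we do not assume one.
Another related problem, arising from Wasserstein projection, was solved by Liu and Luo \cite{LL}
on uniformly convex domains when the density exceeds one.

We show that with a reservoir no convexity is needed, and we determine the optimal regularity.
Throughout, derivatives at boundary points are taken from inside the set under consideration.

\begin{theorem}\label{main1}
Let $\Om\subset\R^n$ be a bounded domain with $C^3$ boundary, and let $f,g\in C^\alpha(\bom)$ be positive, $\alpha\in(0,1)$. Then
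\begin{equation}\label{est1}
\|u\|_{C^{1,1}(\bom)}+\|v\|_{C^{1,1}(\bom)}\le C .
\end{equation}
Moreover $u\in C^{2,\alpha}_{loc}(U)$,
\begin{equation}\label{est2}
C^{-1}I\le D^2u\le CI\quad\text{in }U,
\end{equation}
and $Du:\bU\to\overline{U^*}$ is a bi-Lipschitz map with inverse $Dv$.
The constant $C$ depends only on $n,\alpha,f,g$ and $\Om$.
\end{theorem}

Our second result describes the free boundaries. Let $\nu$ be the unit inner normal of $\pom$.

\begin{theorem}\label{main2}
Under the assumptions of Theorem \ref{main1}, there are nonnegative functions $s,t\in C^1(\pom)$, with $st\equiv0$, such that
\begin{equation}\label{layers}
\begin{split}
\Om\setminus U&=\{b+\tau\nu(b):\ b\in\pom,\ 0<\tau\le s(b)\},\\
\Om\setminus U^*&=\{b+\tau\nu(b):\ b\in\pom,\ 0<\tau\le t(b)\}.
\end{split}
\end{equation}
The sets $U$ and $U^*$ have $C^1$ boundaries, the free boundaries meet $\pom$ tangentially,
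and $Du:\bU\to\overline{U^*}$ is a $C^1$ diffeomorphism.
On the transition set $Z=\{s=t=0\}$ we have
\begin{equation}\label{hessZ}
D^2u=I+\Big(\frac fg-1\Big)\nu\otimes\nu .
\end{equation}
Away from $Z$, the diffeomorphism and the free boundaries are locally $C^{1,\alpha}$,
and they are $C^\infty$ if $\pom,f,g$ are $C^\infty$.
\end{theorem}

Estimate \eqref{est1} cannot be improved to $C^2$, as $\det D^2u$ jumps across the free boundary.
Theorem \ref{main2} is sharp as well.

\begin{theorem}\label{main3}
Let $\Om=B_1(0)$, $f=1+\frac12x_1$ and $g=1$. Then for every $\eps>0$ we have
$s\notin C^{1,\eps}(\pom)$ and $Du\notin C^{1,\eps}(\bU)$.
\end{theorem}

The proofs begin with the following estimate.
It says that the two layers in \eqref{layers} stay a positive distance away from the cut locus of $\pom$.

\begin{lemma}\label{sep}
There is a constant $\theta\in(0,1)$ such that
\begin{equation}\label{sep1}
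2\max\{s(b),t(b)\}\;\nu(b)\cdot(z-b)\le(1-\theta)|z-b|^2\qquad\forall\,b\in\pom,\ z\notin\Om .
\end{equation}
\end{lemma}

Lemma \ref{sep} resembles the fact that the ridge is elastic in elastic-plastic torsion \cite{CF}.
It makes the supporting planes of $u$ along $\pom$ a substitute for a subsolution.
With them we prove a Harnack inequality for $s$ and $t$, which holds at all scales and across $Z$.
This allows us to apply Savin's pointwise estimate \cite{Sa} in balls tangent to $\pom$, rather than in $\Om$.
Legendre duality then carries the estimate from the fixed boundary to the free boundary.

Tangential contact, and the failure of $C^{1,\eps}$ regularity, are known for the classical obstacle problem \cite{SU}.
Tangential contact for uniformly elliptic equations was proved by Indrei and Minne \cite{IM} and Indrei \cite{I}.
We adapt their blow-up argument in \S\ref{s7}, once \eqref{est2} is available.

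Section \ref{s2} collects the basic properties of the potentials, and Lemma \ref{sep} is proved in \S\ref{s3}.
We derive the Harnack inequality in \S\ref{s4} and the boundary $C^{2,\alpha}$ estimate in \S\ref{s5}.
Theorem \ref{main1} is proved in \S\ref{s6}, and Theorems \ref{main2} and \ref{main3} in \S\ref{s7}.

\section{Potentials and active regions}\label{s2}

The letters $c,C$ denote positive constants depending only on $n,\alpha,f,g,\Om$.
They may change from line to line, but never depend on the boundary point or the scale.
We fix $\Lambda$ such that $\Lambda^{-1}\le f(x)/g(y)\le\Lambda$ for all $x,y\in\bom$.

We use the following duality result \cite[\S2]{FG}.
There are an optimal plan $\gamma$ and Lipschitz functions $\varphi,\varphi^*$ on $\bom$, both vanishing on $\pom$, such that
\[
\varphi(x)=\min_{y\in\bom}\{\tfrac12|x-y|^2-\varphi^*(y)\},\qquad
\varphi^*(y)=\min_{x\in\bom}\{\tfrac12|x-y|^2-\varphi(x)\},
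\]
and $\varphi(x)+\varphi^*(y)=\frac12|x-y|^2$ holds $\gamma$-almost everywhere.
By \eqref{marg}, the last equality then holds for every optimal plan.

Extend $\varphi,\varphi^*$ by zero, and put $u=q-\varphi$, $v=q-\varphi^*$.
Since $\varphi,\varphi^*\le\frac12d^2$, the inequality $\varphi(x)+\varphi^*(y)\le\frac12|x-y|^2$ persists on $\R^n\times\R^n$.
Hence $u$ and $v$ are convex, they are Legendre transforms of each other on $\R^n$, and
\[
u,v\ge h\quad\text{in }\R^n,\qquad u=v=q\quad\text{in }\R^n\setminus\Om .
\]
Every optimal plan is concentrated on the graph of the subdifferential $\p u$.
Thus $Du$ is determined almost everywhere in $\Om$, and $u$ is unique.
Each statement about $u$ has a counterpart for $v$, obtained by exchanging $f$ and $g$.

For $b\in\pom$ and $\tau\ge0$, let
\begin{equation}\label{ell}
\ell_{b,\tau}(x)=q(x)-\tfrac12|x-b|^2+\tau\nu(b)\cdot(x-b).
\end{equation}
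This is the affine function with slope $b+\tau\nu(b)$ which equals $u$ and $v$ at $b$.
By \emph{coordinates at $b$} we mean orthonormal coordinates in which $b=0$ and $\nu(b)=e_n$.
The change of coordinates is applied to $\varphi$ and $\varphi^*$.
Near $0$ the domain is then $\{x_n>\rho(x')\}$, where $\rho(0)=0$, $D\rho(0)=0$ and $\|\rho\|_{C^3}\le C$.

\begin{lemma}\label{basic}
There are functions $s,t:\pom\to[0,\operatorname{diam}\Om]$, with $st\equiv0$, such that
\begin{equation}\label{subd}
\p u(b)=\{b+\tau\nu(b):0\le\tau\le t(b)\},\quad
\p v(b)=\{b+\tau\nu(b):0\le\tau\le s(b)\},
\end{equation}
and \eqref{layers} holds. Moreover $\p u(U)\subset\Om$, and \eqref{MA} holds in the sense of Aleksandrov.
\end{lemma}

\begin{proof}
We have $y\in\p u(b)$ if and only if $v(y)=q(y)-\frac12|y-b|^2$.
As $v\ge h$ and $|y-b|\ge d(y)$, this means that $v(y)=h(y)$ and $|y-b|=d(y)$.
So $\p u(b)$ is a closed convex subset of the inner normal ray, and it contains $b$.
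This gives \eqref{subd} and \eqref{layers}.
The pairs $(b,b+t\nu)$ and $(b+s\nu,b)$ lie on the graph of $\p u$, so monotonicity gives $st\le0$.

If $y\in\p u(x)$ and $y\notin\Om$, then $u(x)=q(x)-\frac12|x-y|^2\le h(x)$. Hence $\p u(U)\subset\Om$.
At almost every $x\in\Om\setminus U$, the gradient $Du(x)$ is the nearest boundary point.
Also $\p u(\Om)\subset\bom$, because $\p v(y)=\{y\}$ for $y\notin\bom$.
Computing $\gamma(E\times\Om)$ from each marginal, we obtain
\begin{equation}\label{bal}
\int_{E\cap U}f=\gamma(E\times\Om)=\int_{\p u(E)}g\qquad\text{for Borel sets }E\subset\Om ,
\end{equation}
which is \eqref{MA}.
\end{proof}

By \eqref{subd}, $t(b)$ is the right derivative of $u-q$ at $b$ in the direction $\nu(b)$, and
\begin{equation}\label{ball}
u\ge\ell_{b,\tau}\ \ \text{in }\R^n,\qquad B_\tau(b+\tau\nu(b))\subset U,\qquad\text{for }0\le\tau\le t(b).
\end{equation}
The inclusion holds because $\ell_{b,\tau}>q\ge h$ in this ball.

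We need two facts from the interior theory; see \cite{F17}.
First, if $w$ is convex on a convex set $E$, with $\det D^2w\ge\Lambda^{-1}$ and $0\le w\le\eta$ there, then
\begin{equation}\label{vol}
|E|\le C\eta^{n/2}.
\end{equation}
The second is Caffarelli's interior estimate, in the following form.

\begin{lemma}\label{int}
Let $\ell$ support $u$ at $x\in U$, and suppose that
$B_{\kappa r}(x)\subset\{u<\ell+r^2\}\subset U$ for some $\kappa,r>0$.
Then, in $B_{\kappa r/2}(x)$,
\[
C_\kappa^{-1}I\le D^2u\le C_\kappa I,\qquad [D^2u]_{C^\alpha}\le C_\kappa r^{-\alpha}.
\]
\end{lemma}

\begin{proof}
By \eqref{vol} the section $\{u<\ell+r^2\}$ lies in $B_{C_\kappa r}(x)$, so a dilation normalises it.
By \cite{C90a,C91}, the function $r^{-2}(u-\ell)(x+r\,\cdot)$ is strictly convex and satisfies interior $C^{1,\beta}$ estimates.
The right hand side of its equation is therefore H\"older continuous, and \cite{C90b} gives $C^{2,\alpha\beta}$ estimates.
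Now the right hand side is $C^\alpha$, and we apply \cite{C90b} again.
\end{proof}

\section{Uniform separation from the cut locus}\label{s3}

In this section we prove Lemma \ref{sep}.
If it failed, some sub-level sets of $u$ would be too large for \eqref{vol}.
The computation in Case 2 is a version of the one used for uniformly convex domains in \cite{TW} and \cite[Proposition 3.2]{Sa}.
In our setting the equation may degenerate near $\pom$, so the volume has to be found inside the ball \eqref{ball}.

\begin{proof}[Proof of Lemma \ref{sep}]
By symmetry we consider only $t$. It suffices to take $z\in\pom$.
Indeed, \eqref{sep1} says that $z$ is not in the open ball of radius $t(b)/(1-\theta)$ tangent to $\pom$ at $b$ from inside.
If this ball misses $\pom$, it lies in $\Om$.

Suppose that there are points $b_k\ne z_k$ on $\pom$ with
\[
2t(b_k)\,\nu(b_k)\cdot(z_k-b_k)\ge(1-\tfrac1k)|z_k-b_k|^2 .
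\]
We may assume that $b_k\to b$, $z_k\to z$ and $t(b_k)\to\tau$.
Then $\tau>0$ since $\pom\in C^2$, and $\tau\le t(b)$ since the graph of $\p u$ is closed.
Use coordinates at $b$, and let
\[
w=u-\ell_{b,\tau}\ge0,\qquad D=B_\tau(\tau e_n)=\{|x|^2<2\tau x_n\}.
\]
By \eqref{ball}, $\det D^2w\ge\Lambda^{-1}$ in $D$. On $\pom$ we have $w=\frac12|x|^2-\tau x_n$.
Write $X(x')=(x',\rho(x'))$.

\emph{Case 1: $z\neq0$.} Then $w(z)=0$, so $z\in\p D$ and $z_n>0$.
For small $r>0$, consider the simplex with vertices $0$, $z$ and $X(re_i)$, $1\le i\le n-1$.
Its volume is at least $cr^{n-1}$, and $w\le Cr^2$ on it by convexity.
Dilate it by the factor $\frac12$ about $z/2$.
The new simplex lies within distance $Cr$ of the segment $[z/4,3z/4]$, and hence in $D$.
Now \eqref{vol} gives $r^{n-1}\le Cr^n$, which is false for small $r$.

\emph{Case 2: $z=0$.} We may assume that $(z_k-b_k)/|z_k-b_k|\to e_1$. In the limit we get $\tau\rho_{11}(0)\ge1$.
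The function $W=w\circ X$ is $C^3$ and nonnegative, with $W(0)=0$ and $W_{11}(0)=1-\tau\rho_{11}(0)\le0$.
Therefore $\tau\rho_{11}(0)=1$ and $W(\pm re_1)=o(r^3)$.
Choose $\eta=\eta(r)>0$ such that
\[
W(\pm re_1)\le\eta,\qquad \eta=o(r^3)\quad\text{as }r\to0 .
\]
Consider the simplex with vertices $0$, $p^\pm=X(\pm re_1)$ and $X(\sqrt\eta\,e_i)$, $2\le i\le n-1$.
On it $w\le C\eta$. Since $p^\pm_n=r^2/(2\tau)+o(r^2)$, its volume is at least $cr^3\eta^{(n-2)/2}$.

Dilate this simplex by the factor $\frac12$ about $\frac12(p^++p^-)$.
At the images of $p^\pm$ we have $|x|^2=\frac14r^2+o(r^2)$ and $2\tau x_n=r^2+o(r^2)$.
At the other vertices, $|x|^2=o(r^2)$ and $2\tau x_n=\frac12r^2+o(r^2)$.
So the new simplex lies in $D$. By \eqref{vol} we obtain $r^3\le C\eta$, contrary to the choice of $\eta$.
\end{proof}

We record two consequences. By \eqref{ell} and \eqref{sep1},
\begin{equation}\label{sep2}
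(u-\ell_{b,\tau})(z)\ge\tfrac\theta2|z-b|^2\qquad\text{for }z\notin\Om,\ \ 0\le\tau\le t(b).
\end{equation}
Next put $m=s+t$. By Lemma \ref{sep} and the uniform interior ball condition, there is $r_0>0$ such that
$\Om$ contains the ball of radius $m(b)+2r_0$ tangent at $b$, for every $b\in\pom$.
Hence the closure of
\[
\mathcal N=\{b+\tau\nu(b):\ b\in\pom,\ 0\le\tau\le m(b)+r_0\}
\]
contains no focal point and no point with two nearest boundary points.
On it $(b,\tau)$ are $C^2$ coordinates, the nearest point projection $\pi$ is $C^2$, the functions $d,h$ are $C^3$, and $Dh=\pi$.

\section{A Harnack inequality on the boundary}\label{s4}

The next lemma controls $t$ at every scale, including near its zeros.
It plays the role of Krylov's boundary Harnack inequality \cite{Kr}, and the barrier is of the kind used in \cite[\S4]{Sa}.
From the equation we use only $\det D^2u\le\Lambda$, so the position of the free boundary does not matter.

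\begin{lemma}\label{har}
There are constants $\eps_0,\sigma_0,C>0$ with the following property.
Let $b\in\pom$, $R>0$ and $0\le\tau\le\inf_{\pom\cap B_R(b)}t$, and put
\[
\sigma=t(b)-\tau+R,\qquad \delta=\eps_0R^2/\sigma .
\]
Then
\begin{equation}\label{har1}
t(z)-\tau\le C\sigma\qquad\forall\,z\in\pom\cap B_{R/4}(b).
\end{equation}
If $\sigma\le\sigma_0$, then also
\begin{equation}\label{har2}
u-\ell_{b,\tau}\le CR^2\qquad\text{in }\Om\cap B_{\delta/2}(b).
\end{equation}
\end{lemma}

\begin{proof}
Fix $M$ with $2M(\theta/16)^{n-1}>\Lambda$, and then $\eps_0\le\frac18$ with $\eps_0+M\eps_0^2\le\theta/64$.
We take $\sigma_0$ small in terms of these constants.
As $t$ is bounded, \eqref{har1} is trivial for $\sigma>\sigma_0$. So we assume $\sigma\le\sigma_0$.

Then $R\le\sigma_0$ and $\eps_0R^2/\sigma_0\le\delta\le\eps_0R$. In coordinates at $b$, it follows that
\begin{equation}\label{flat}
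|\rho(x')|\le\delta/4\qquad\text{for }|x'|\le3R .
\end{equation}
Let $w=u-\ell_{b,\tau}$, and
\[
Q=\{|x'|<R/2,\ \rho(x')<x_n<\delta\},\qquad Q'=Q\cap\{x_n\le\delta/2\}.
\]

\emph{Step 1: a lower bound.} Let $x\in\overline Q$, $z=\pi(x)$ and $d=d(x)$.
Then $d\le2\delta$ and $|z|<R$, so $t(z)\ge\tau$.
Using $x=z+d\nu(z)$, \eqref{sep2} and $|z\cdot\nu(z)|\le C|z|^2$, we compute
\begin{align*}
(\ell_{z,\tau}-\ell_{b,\tau})(x)
&=\tfrac12|z|^2-\tau z_n+d\,z\cdot\nu(z)+\tau d\,(1-\nu_n(z))\\
&\ge(\tfrac\theta2-Cd)|z|^2\ge\tfrac\theta4|z|^2 .
\end{align*}
Also $|x'|\le(1+Cd)|z|\le\sqrt2\,|z|$. Since $u\ge\ell_{z,t(z)}$, we obtain
\begin{equation}\label{low}
w(x)\ge\tfrac\theta8|x'|^2+\big(t(z)-\tau\big)d(x)\qquad\forall\,x\in\overline Q .
\end{equation}

\emph{Step 2: an upper bound.} On the graph of $\rho$ over $\{|x'|\le3R\}$ we have
$w=\frac12|x|^2-\tau x_n\le C_1R^2$, where $C_1\ge1$. We \emph{claim} that
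\begin{equation}\label{up}
w\le C_1R^2\qquad\text{in }Q'.
\end{equation}
Suppose that $w(a)>C_1R^2$ for some $a\in Q'$. Let $x\in\overline Q$ with $x_n=\delta$.
The point $x^*=3a-2x$ satisfies $|(x^*)'|\le3R$ and $x^*_n\le-\delta/2$.
By \eqref{flat}, the segment $[a,x^*]$ meets the graph of $\rho$, at a point where $w<w(a)$.
Convexity along this line gives $w(x)\ge w(a)$. Thus $w\ge R^2$ on the top of $Q$.

Consider the barrier
\[
P=\tfrac\theta{32}|x'|^2+\sigma x_n+Mx_n^2,\qquad \det D^2P>\Lambda .
\]
On the bottom of $Q$, we have $P\le(\frac\theta{32}+C\sigma_0)|x'|^2\le\frac\theta8|x'|^2\le w$.
In $\overline Q$,
\[
\sigma|x_n|+Mx_n^2\le(\eps_0+M\eps_0^2)R^2\le\tfrac\theta{64}R^2,
\]
so $P\le\frac\theta{32}R^2$. Hence $P\le w$ on the top, and by \eqref{low} also on the side $\{|x'|=R/2\}$.
The comparison principle gives $P\le w$ in $Q$.
Taking the derivative at $0$ in the direction $e_n$, we find $\sigma\le t(b)-\tau$. This contradicts $R>0$, and proves \eqref{up}.

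Since $\Om\cap B_{\delta/2}\subset Q'$, \eqref{har2} follows.
For $z\in\pom\cap B_{R/4}$, the point $z+\frac\delta4\nu(z)$ lies in $Q'$.
There \eqref{low} and \eqref{up} give $(t(z)-\tau)\delta/4\le C_1R^2$, which is \eqref{har1}.
\end{proof}

\begin{corollary}\label{growth}
For every $b\in\pom$,
\begin{equation}\label{gr}
0\le(u-\ell_{b,0})(x)\le C\big(|x-b|+t(b)\big)^2\qquad\forall\,x\in\R^n .
\end{equation}
The function $t$ is H\"older continuous, and for some $\beta\in(0,1)$,
\begin{equation}\label{hol}
\osc_{\pom\cap B_r(b)}t\le C\,t(b)\Big(\frac r{t(b)}\Big)^{\beta}\qquad\text{if }0<r\le t(b).
\end{equation}
\end{corollary}

\begin{proof}
Estimate \eqref{gr} is clear outside $\Om$. For $x\in\Om$, take $\tau=0$ and $R=5\eps_0^{-1}(|x-b|+t(b))$.
Then $\sigma\le2R$ and $\delta>2|x-b|$.
If $2R\le\sigma_0$ we use \eqref{har2}. Otherwise we use that $u-q$ is bounded.

Let $\omega(R)$ and $\tau$ be the oscillation and the infimum of $t$ on $\pom\cap B_R(b)$.
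For boundary points $b_1,b_2\in B_{R/16}(b)$, apply \eqref{har1} at $b_1$ with radius $R/2$.
This gives $t(b_2)-\tau\le C(t(b_1)-\tau+R)$, with $C>1$. Hence
\[
\omega(R/16)\le(1-C^{-1})\,\omega(R)+R .
\]
By iteration, $\omega(r)\le C(r/R)^\beta(\omega(R)+R)$ for $r\le R$. So $t$ is H\"older continuous.
Finally, \eqref{har1} with $\tau=0$ and radius $4R$ gives $\omega(R)\le C(t(b)+R)$. Taking $R=t(b)$ we obtain \eqref{hol}.
\end{proof}

\section{Boundary $C^{2,\alpha}$ regularity}\label{s5}

In this section we estimate $u$ near a boundary point where $t>0$, at the scale $t(b)$.
The constants must not deteriorate as $t(b)\to0$.
We use the following special case of Savin's theorem, see \cite[Theorem 1.1]{Sa} and its quantitative form in \cite[\S7]{Sa}.

\begin{lemma}[Savin]\label{savin}
Let $D=B_1(e_n)$, and let $w\in C(\overline D)$ be a convex solution of $\det D^2w=F$, with $\Lambda^{-1}\le F\le\Lambda$.
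Assume that $w\ge0$, $w(0)=0$, and that $\eps x_n$ does not support $w$ for any $\eps>0$.
Assume also that
\[
|F-F(0)|\le M|x|^{\alpha'}\ \text{ in }D\cap B_\mu,\qquad
|w-p(x')|\le M|x'|^{2+\alpha'}\ \text{ on }\p D\cap B_\mu,
\]
where $\mu,M>0$, $\alpha'\in(0,1)$, and $p$ is a quadratic form with $\mu|x'|^2\le p\le M|x'|^2$.
Then there is a quadratic polynomial $P$ such that
\[
\det D^2P=F(0),\qquad |D^2P|\le C,\qquad |w-P|\le C|x|^{2+\alpha'}\ \text{ in }D\cap B_c ,
\]
where $c,C$ depend only on $n,\Lambda,\alpha',\mu,M$.
\end{lemma}

The polynomial $P$ is convex, being a limit of quadratic rescalings of $w$ on a half-space. So $D^2P\ge cI$.

\begin{lemma}\label{bdry}
Let $b\in\pom$ with $t_b:=t(b)>0$. Then $\Om\cap B_{c_1t_b}(b)\subset U$, and
\begin{equation}\label{bd}
C^{-1}I\le D^2u\le CI,\qquad [D^2u]_{C^\alpha}\le Ct_b^{-\alpha}\qquad\text{in }\bom\cap B_{c_1t_b}(b),
\end{equation}
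where $c_1$ and $C$ are independent of $b$.
\end{lemma}

\begin{proof}
\emph{Step 1: a $C^{1,\beta'}$ estimate.} Let $\beta'=\beta/(2-\beta)$. We first show that
\begin{equation}\label{c1a}
0\le(u-\ell_{b,t_b})(x)\le Ct_b^2\Big(\frac{|x-b|}{t_b}\Big)^{1+\beta'}\qquad\forall\,x\in\bom\cap B_{ct_b}(b).
\end{equation}
Apply Lemma \ref{har} with $R=\kappa t_b$, $\kappa$ small, and $\tau=\inf_{\pom\cap B_R(b)}t$.
By \eqref{hol}, $\sigma\le C\kappa^\beta t_b\le\sigma_0$, so $\delta\ge c\kappa^{2-\beta}t_b$.
In $\Om\cap B_{\delta/2}(b)$ we have
\[
u-\ell_{b,t_b}\le u-\ell_{b,\tau}+\sigma\delta\le C\kappa^2t_b^2 .
\]
Given $x$, choose $\kappa$ with $c\kappa^{2-\beta}t_b=4|x-b|$. This gives \eqref{c1a}.

Now let $x\in\Om\cap B_{ct_b}(b)$, $z=\pi(x)$ and $y\in\p u(x)$.
For small $c$, \eqref{hol} gives $\frac12t_b\le t(z)\le2t_b$. So, by \eqref{ball},
\begin{equation}\label{Dz}
B_{d(x)}(x)\subset D_z:=B_{t(z)}\big(z+t(z)\nu(z)\big)\subset U .
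\end{equation}
By convexity and \eqref{c1a} at $z$, applied in $B_{d(x)}(x)$, we have
$|y-z-t(z)\nu(z)|\le Ct_b(d(x)/t_b)^{\beta'}$. Using \eqref{hol} again, we obtain
\begin{equation}\label{grad}
|y-b-t_b\nu(b)|\le Ct_b\Big(\frac{|x-b|}{t_b}\Big)^{\beta'} .
\end{equation}

\emph{Step 2: an expansion in the tangent ball.} In coordinates at $b$, let
\[
w(x)=t_b^{-2}(u-\ell_{b,t_b})(t_bx).
\]
The ball $D_b$ becomes $D=B_1(e_n)$.
There $\det D^2w=F$, where $F(x)=f(t_bx)/g(Du(t_bx))$ almost everywhere.
Set $F(0)=f(b)/g(b+t_b\nu(b))$. By \eqref{grad}, $|F-F(0)|\le C|x|^{\alpha\beta'}$ near $0$.

On the rescaled boundary $x_n=t_b^{-1}\rho(t_bx')$ we have
\[
w=\tfrac12|x|^2-x_n=p(x')+O(|x'|^3),\qquad
p(x')=\tfrac12|x'|^2-\tfrac12t_b\,D^2\rho(0)x'\cdot x' ,
\]
and $p\ge\frac\theta2|x'|^2$ by \eqref{sep2}.
The vertical segment joining this graph to $\p D$ has length $O(|x'|^2)$.
By \eqref{grad}, the subgradients of $w$ inside this segment are $O(|x'|^{\beta'})$.
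Hence $w=p(x')+O(|x'|^{2+\beta'})$ on $\p D$ near $0$.
By \eqref{c1a}, no plane $\eps x_n$ with $\eps>0$ supports $w$.

So Lemma \ref{savin} applies, with $\alpha'=\alpha\beta'$ and constants independent of $b$.
We scale back, and do the same at each $z\in\pom\cap B_{ct_b}(b)$.
This gives quadratic polynomials $P_z$ with $cI\le D^2P_z\le CI$ and
\begin{equation}\label{exp}
|u-P_z|\le Ct_b^{-\alpha'}|x-z|^{2+\alpha'}\qquad\text{in }D_z\cap B_{ct_b}(z).
\end{equation}

\emph{Step 3: conclusion.} Let $x\in\Om\cap B_{ct_b}(b)$, $z=\pi(x)$ and $d=d(x)$.
By \eqref{Dz} and \eqref{exp}, $|u-P_z|\le C(d/t_b)^{\alpha'}d^2$ in $B_d(x)$.
When $d/t_b$ is small, a section of $u$ at $x$ of height $cd^2$ therefore lies between $B_{c'd}(x)$ and $B_{d/2}(x)$.
Lemma \ref{int} gives the first estimate in \eqref{bd}, together with $[D^2u]_{C^\alpha}\le Cd^{-\alpha}$ in $B_{cd}(x)$.

It follows that \eqref{grad} holds with exponent $1$, and that $G=f/g(Du)$ has bounded $C^\alpha$ norm in $\Om\cap B_{ct_b}(b)$.
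Repeating Step 2, we obtain \eqref{exp} with $\alpha'=\alpha$. In $B_{cd}(x)$,
\[
a^{ij}D_{ij}(u-P_z)=G-G(z),\qquad
(a^{ij})=\int_0^1\operatorname{cof}\big(\xi D^2u+(1-\xi)D^2P_z\big)\,d\xi .
\]
The coefficients are uniformly elliptic, with $C^\alpha$ seminorm at most $Cd^{-\alpha}$.
The interior Schauder estimate \cite{GT} yields, after decreasing $c$,
\begin{equation}\label{whit}
|D^2u-D^2P_z|\le C(d/t_b)^\alpha,\qquad [D^2u]_{C^\alpha}\le Ct_b^{-\alpha}\qquad\text{in }B_{cd}(x).
\end{equation}

For two boundary points $z,\tilde z$ near $b$, let $r=|z-\tilde z|$.
The ball $B_r(z+4r\nu(z))$ lies in $D_z\cap D_{\tilde z}$.
Comparing the two expansions there gives $|D^2P_z-D^2P_{\tilde z}|\le C(r/t_b)^\alpha$.
If $|x-\tilde x|\ge c\max\{d(x),d(\tilde x)\}$, this and the first part of \eqref{whit} give
$|D^2u(x)-D^2u(\tilde x)|\le C(|x-\tilde x|/t_b)^\alpha$.
Otherwise the second part of \eqref{whit} gives the same bound. This proves \eqref{bd}.
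\end{proof}

\section{Proof of Theorem \ref{main1}}\label{s6}

For $b\in\pom$ put
\[
x_b=b+s(b)\nu(b),\qquad y_b=b+t(b)\nu(b).
\]
Since $st=0$, we have $y_b\in\p u(x_b)$.
Since $s$ and $t$ are continuous, $\p U=\{x_b:b\in\pom\}$ and $\p U^*=\{y_b:b\in\pom\}$. Define
\[
E_b(x)=u(x)-u(x_b)-y_b\cdot(x-x_b),\qquad E_b^*(y)=v(y)-v(y_b)-x_b\cdot(y-y_b).
\]
These are Legendre transforms of each other in the variables $x-x_b$ and $y-y_b$. If $y\in\p u(x)$, then
\begin{equation}\label{breg}
E_b^*(y)=u(x_b)-u(x)-y\cdot(x_b-x)=(x-x_b)\cdot(y-y_b)-E_b(x).
\end{equation}

As in \cite{C96}, an upper bound for one potential gives a lower bound for the other.
The functions $u-\ell_{b,0}$ and $v-\ell_{b,0}$ are conjugate in the variables $x-b$ and $y-b$.
So \eqref{gr} and its counterpart for $v$ give, with $m=m(b)$,
\begin{equation}\label{large}
c|\cdot-b|^2-Cm^2\le u-\ell_{b,0},\ v-\ell_{b,0}\le C\big(|\cdot-b|^2+m^2\big)\qquad\text{in }\R^n .
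\end{equation}
By \eqref{gr} and convexity, for $y\in\p u(x)$ we also have
\begin{equation}\label{large2}
|y-b|\le C(|x-b|+m),\qquad |x-b|\le C(|y-b|+m).
\end{equation}
We now combine these large scale estimates with Lemma \ref{bdry}.

\begin{lemma}\label{quad}
For all $b\in\pom$, $x\in U$ and $y\in\p u(x)$,
\[
E_b(x)\le C|x-x_b|^2,\qquad E_b^*(y)\ge c|x-x_b|^2 .
\]
\end{lemma}

\begin{proof}
If $m(b)=0$, this follows from \eqref{large} and \eqref{large2}.

Suppose that $t_b=t(b)>0$, so that $x_b=b$ and $m=t_b$. We prove the following, for $x\in\Om$ and $y\in\p u(x)$:
\begin{itemize}
\item[(a)] $E_b(x)\le C|x-b|^2$ and $|y-y_b|\le C|x-b|$;
\item[(b)] $E_b\ge c|\cdot-b|^2$ in all of $\R^n$;
\item[(c)] $E_b^*(y)\ge c|x-b|^2$.
\end{itemize}
By Lemma \ref{bdry} and \eqref{grad}, for $x\in\Om\cap B_{ct_b}(b)$ we have
\begin{align*}
E_b(x)&=\tfrac12D^2u(b)(x-b)\cdot(x-b)+O(t_b^{-\alpha}|x-b|^{2+\alpha}),\\
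y-y_b&=D^2u(b)(x-b)+O(t_b^{-\alpha}|x-b|^{1+\alpha}).
\end{align*}
Together with \eqref{breg}, this proves (a), (b), (c) in $\Om\cap B_{c_2t_b}(b)$ for a small $c_2$.
For $|x-b|\ge c_2t_b$, (a) follows from \eqref{large} and \eqref{large2}.

Outside $\Om$, (b) is \eqref{sep2}. So (b) holds in $B_{c_2t_b}(b)$, and by convexity $E_b\ge ct_b|x-b|$ outside this ball.
This proves (b) for $|x-b|\le Ct_b$. For $|x-b|\ge Ct_b$, with $C$ large, it follows from \eqref{large}.

To prove (c) for $|x-b|\ge c_2t_b$, let $\bar x\in[b,x]$ satisfy $|\bar x-b|=\frac12c_2t_b$.
Put $\bar y=Du(\bar x)$ if $\bar x\in\Om$, and $\bar y=\bar x$ otherwise. In both cases $\bar y\in\p u(\bar x)$.
By \eqref{breg} and the convexity of $u$ on $[b,x]$, we have $E_b^*(y)\ge E_b^*(\bar y)$.
In the first case $E_b^*(\bar y)\ge ct_b^2$ by what we have proved, and in the second $E_b^*(\bar y)=\frac12|\bar x-b|^2$.
Thus $E_b^*(y)\ge ct_b^2$.
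On the other hand $E_b^*=v-\ell_{b,0}$, so \eqref{large} and \eqref{large2} give $E_b^*(y)\ge c|x-b|^2-Ct_b^2$.
These two bounds imply (c).

Finally suppose that $s(b)>0$, so that $y_b=b$. By (b) for $v$, we have $E_b^*\ge c|\cdot-b|^2$ in $\R^n$. Hence
\begin{equation}\label{fbup}
E_b\le C|\cdot-x_b|^2\qquad\text{in }\R^n .
\end{equation}
If $x\in U$, then $y\in\Om$ by Lemma \ref{basic}, and $x\in\p v(y)$.
So (a) for $v$ gives $|x-x_b|\le C|y-b|$. Therefore $E_b^*(y)\ge c|x-x_b|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $x\in U$ and $r=\dist(x,\p U)$, and let $\ell$ support $u$ at $x$, with slope $y$.
By \eqref{breg} and Lemma \ref{quad},
\[
(u-\ell)(x_b)=E_b^*(y)\ge cr^2\qquad\forall\,b\in\pom .
\]
So the convex set $\{u<\ell+cr^2\}$ misses $\p U$, and is contained in $U$.
If $x_b$ is a point of $\p U$ nearest to $x$, then $0\le E_b\le Cr^2$ in $B_r(x)$.
By convexity, $u-\ell\le Cr|\cdot-x|$ in $B_{r/2}(x)$, so this section contains a ball $B_{c'r}(x)$.
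Lemma \ref{int} now gives \eqref{est2}, and
\begin{equation}\label{inner}
[D^2u]_{C^\alpha(B_{cr}(x))}\le Cr^{-\alpha}.
\end{equation}

In $\Om\setminus\bU$ we have $u=h$, and $D^2h$ is bounded on $\mathcal N$.
At free boundary points we have \eqref{fbup}.
Thus, near each point of $\Om$, the convex function $u$ is touched from above by a paraboloid of opening $C$.
Hence $0\le D^2u\le CI$ in $\Om$ in the sense of distributions.
As $\pom$ is $C^1$, this and the same argument for $v$ prove \eqref{est1}.

Let $x\in U$ and $y=Du(x)\in\Om$. If $y\notin U^*$, then $y\in\p u(b)$ for some $b$ with $t(b)>0$.
This means $E_b^*(y)=0$, contrary to Lemma \ref{quad}.
So $Du(U)\subset U^*$, and likewise $Dv(U^*)\subset U$.
The two maps are Lipschitz and inverse to each other, and so are their extensions to the closures.
\end{proof}

\section{Proof of Theorems \ref{main2} and \ref{main3}}\label{s7}

\subsection{Regularity away from the transition set}
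By Theorem \ref{main1} and \eqref{subd}, $Du(x_b)=y_b$ and $t(b)=(Du(b)-b)\cdot\nu(b)$.
In particular $t$ is Lipschitz, and so is $s$.

If $t(b)>0$, Lemma \ref{bdry} shows that $u$ is $C^{2,\alpha}$ up to $\pom$ near $x_b=b$, and hence that $t$ is $C^{1,\alpha}$ near $b$.
If $s(b)>0$, it applies to $v$. Then $s$ is $C^{1,\alpha}$ near $b$,
and $Du$ maps $\bU\cap B_{cs(b)}(x_b)$ into $\bom\cap B_{c_1s(b)}(b)$.
Since $D^2u=(D^2v)^{-1}\circ Du$, we obtain in both cases
\begin{equation}\label{near}
[D^2u]_{C^\alpha(\bU\cap B_{cm(b)}(x_b))}\le Cm(b)^{-\alpha}.
\end{equation}
When the data are smooth, $u$ near a point of $\{t>0\}$ and $v$ near a point of $\{s>0\}$
are $C^{2,\alpha}$ solutions of uniformly elliptic Dirichlet problems with smooth data.
They are then $C^\infty$ by the Schauder theory \cite{GT}, and so are their Legendre transforms.
This proves the last sentence of Theorem \ref{main2}.

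For $x\in\bU$ near $Z$, put $b=\pi(x)$ and
\[
r_x=d(x)+t(b)=|x-x_b|+m(b).
\]
If $r_x>0$, then
\begin{equation}\label{scaled}
[D^2u]_{C^\alpha(\bU\cap B_{c_3r_x}(x))}\le Cr_x^{-\alpha}.
\end{equation}
Indeed, when $|x-x_b|\le cm(b)$ this follows from \eqref{near}.
Otherwise $|x-x_b|\ge cr_x$. The Lipschitz function $d-s\circ\pi$ equals $|x-x_b|$ at $x$ and vanishes on $\p U$.
So $\dist(x,\p U)\ge cr_x$, and \eqref{inner} applies.

\subsection{Blow-up at a transition point}
Near $\pom$, extend the normal by $\nu=Dd$, and set
\[
\psi=u-h\ge0,\qquad V=D\psi-(D\psi\cdot\nu)\nu .
\]
Then $\psi\in C^{1,1}$ and $D\psi=0$ in $\Om\setminus U$. On $\pom$ we have $\psi=0$ and $D\psi=t\nu$.
So $V$ is Lipschitz and vanishes on $\pom$, whence $|V|\le Cd$.
Following \cite{IM,I}, we blow up along a sequence on which the ratio $|V|/d$ is extremal.

\begin{lemma}\label{tan}
If $z\in Z$, then $V(x)=o(d(x))$ as $x\to z$ in $\Om$.
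\end{lemma}

\begin{proof}
Let $N=\limsup_{x\to z}|V|/d<\infty$, and suppose that $N>0$.
Choose $x_k\in U$ with $x_k\to z$ and $|V(x_k)|/d(x_k)\to N$.
Let $b_k=\pi(x_k)$ and $r_k=r_{x_k}\to0$. In coordinates at $b_k$, define
\[
\psi_k(x)=r_k^{-2}\psi(r_kx),\qquad u_k(x)=r_k^{-2}u(r_kx).
\]
The rescaled domains converge to $\R^n_+=\{x_n>0\}$, and $\psi_k(0)=0$, $|D\psi_k(0)|\le1$, $|D^2\psi_k|\le C$.
Along a subsequence, $\psi_k$ converges locally in $C^1$ to a function $\psi_0\ge0$.
As $D^2h=I-\nu\otimes\nu$ on $\pom$, we have $u_k\to u_0=\psi_0+\frac12|x'|^2$.
By the definition of $N$,
\[
|D_{x'}\psi_0|\le Nx_n\qquad\text{in }\R^n_+ .
\]
In $U_0=\{\psi_0>0\}$, estimates \eqref{est2} and \eqref{inner} pass to the limit, and $\det D^2u_0=f(z)/g(z)$.
Hence $u_0$ is smooth there. For a unit vector $e\perp e_n$, the function
\[
\zeta=Nx_n-\p_e\psi_0=Nx_n+e\cdot x-\p_eu_0\ge0
\]
solves the uniformly elliptic equation $u_0^{ij}\zeta_{ij}=0$ in $U_0$, where $(u_0^{ij})=(D^2u_0)^{-1}$.

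We \emph{claim} that, for a suitable $e$, $\zeta$ vanishes at some point of $\R^n_+$.
We may assume that $d(x_k)/r_k\to\bar d\in[0,1]$.
If $\bar d>0$, then $|D_{x'}\psi_0(\bar de_n)|=N\bar d$, and the claim follows.

If $\bar d=0$, then $t(b_k)/r_k\to1$.
By Lemma \ref{bdry}, the functions $\psi_k$ are bounded in $C^{2,\alpha}$ up to the boundary in a fixed ball about $0$.
Since $\p_n\psi_0(0)=1$, the set $U_0$ contains a half-ball about $0$.
The fields $r_k^{-1}V(r_k\,\cdot)$ vanish at $0$, are bounded in $C^{1,\alpha}$, and converge to $D_{x'}\psi_0$.
Therefore $|\p_nD_{x'}\psi_0(0)|=N$. So $\zeta(0)=\p_n\zeta(0)=0$ for a suitable $e$, and the claim follows from Hopf's lemma.

In $\R^n_+\setminus U_0$ we have $D\psi_0=0$, so $\zeta=Nx_n>0$.
The zero set of $\zeta$ in $\R^n_+$ is thus contained in $U_0$, and it is open by the strong maximum principle.
Being also closed and nonempty, it is all of $\R^n_+$. Then $\p_e\psi_0\equiv Nx_n$, which contradicts $\psi_0\ge0$.
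\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $z\in Z$, let $x\in U$ be close to $z$, and put $r=r_x$. Fix a small $\eps>0$.
Since $d-s\circ\pi$ is Lipschitz, the ball $B'=B_{c\eps r}(x+\eps r\nu(x))$ lies in $U\cap B_{c_3r}(x)$.
By Lemma \ref{tan} and \eqref{scaled},
\[
|V|=o(r),\qquad |DV-DV(x)|\le C\eps^\alpha\qquad\text{in }B'.
\]
Hence $|DV(x)|\le\eps^{-1}o(1)+C\eps^\alpha$ as $x\to z$. As $\eps$ is arbitrary, $DV(x)\to0$.

Since $D\psi(z)=0$, this means that $(I-\nu\otimes\nu)D^2\psi\to0$, that is,
\[
D^2u-(I-\nu\otimes\nu)-u_{\nu\nu}\,\nu\otimes\nu\to0\qquad\text{as }x\to z\text{ in }U .
\]
Since $Du(z)=z$, equation \eqref{MA} gives $u_{\nu\nu}\to f(z)/g(z)$.
Thus $D^2u$ extends continuously to $\bU$, and \eqref{hessZ} holds. The same is true for $v$.

On $\{t>0\}$, the derivative of $t=D\psi\cdot\nu$ along a unit tangent vector $e$ is
$D^2\psi\,e\cdot\nu+D\psi\cdot\p_e\nu$. It tends to zero as the point approaches $Z$.
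The boundary of $\{t>0\}$ in $\pom$ is contained in $Z$, because $st\equiv0$.
Hence $t\in C^1(\pom)$, with $\nabla t=0$ on $\{t=0\}$, and the same holds for $s$.
So $\p U$ and $\p U^*$ are $C^1$ normal graphs over $\pom$, tangent to $\pom$ wherever they touch it.
Finally, $Du$ and $Dv$ are $C^1$ on the closed active regions and inverse to each other.
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem \ref{main3}]
By uniqueness, $u$ and $v$ are invariant under the orthogonal maps fixing $e_1$. So $s$ and $t$ depend only on $x_1$.
By \eqref{bal} and its counterpart for $v$, we have $\int_Uf=|U^*|$.
As $\int_\Om f=|\Om|$, it follows that $\int_{\Om\setminus U}f=|\Om\setminus U^*|$.
Hence $t-s$ either vanishes identically or changes sign. In both cases there is a point $z\in Z$ with $z_2>0$.

Let $\zeta=x_1\p_2u-x_2\p_1u$. It vanishes on $\{x_2=0\}$ by symmetry.
It also vanishes on $\p U$, because $Du(x_b)=y_b$ is parallel to $x_b$.
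Differentiating $\log\det D^2u=\log f$ along the rotation, we get
\[
u^{ij}\zeta_{ij}=-\frac{x_2}{2f}<0\qquad\text{in }U^+=U\cap\{x_2>0\}.
\]
Therefore $\zeta>0$ in $U^+$. On the other hand, \eqref{hessZ} and $Du(z)=z$ give $D\zeta(z)=0$.

Suppose that, for some $\eps\in(0,1)$,
\begin{equation}\label{false}
s(b)\le C|b-z|^{1+\eps}\qquad\forall\,b\in\pom .
\end{equation}
Let $\xi$ be coordinates at $z$.
For $M$ large and $r$ small, the set $G=\{M|\xi|^{1+\eps}<\xi_n,\ |\xi|<r\}$ satisfies $\overline G\setminus\{0\}\subset U^+$. Put
\[
\phi=\xi_n+M'\xi_n^{1+\eps}-2M|\xi|^{1+\eps}.
\]
By \eqref{est2}, $u^{ij}\phi_{ij}\ge c\eps M'\xi_n^{\eps-1}-CM|\xi|^{\eps-1}\ge0$ in $G$ if $M'$ is large.
After decreasing $r$, we have $\phi\le0$ on the part of $\p G$ where $\xi_n=M|\xi|^{1+\eps}$.
On the remaining part, $\zeta$ has a positive lower bound.
The maximum principle gives $\zeta\ge\kappa\phi$ in $G$ for some $\kappa>0$, which contradicts $D\zeta(z)=0$.

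So \eqref{false} fails for every $\eps>0$. Since $s(z)=0$ and $\nabla s(z)=0$, we conclude that $s\notin C^{1,\eps}(\pom)$.
If $Du$ were in $C^{1,\eps}(\bU)$, then \eqref{hessZ} would give
\[
D\psi(x)=f(z)\,\big(\nu(z)\cdot(x-z)\big)\nu(z)+O(|x-z|^{1+\eps})\qquad\text{in }\bU\text{ near }z .
\]
When $s(b)>0$ we have $D\psi(x_b)=0$, so $\nu(z)\cdot(x_b-z)=O(|b-z|^{1+\eps})$.
This implies \eqref{false}, a contradiction.
\end{proof}

\begin{remark}
Sections \ref{s3} and \ref{s4} use only that $f$ and $g$ are bounded between positive constants.
For such measurable densities, the free boundaries are therefore H\"older continuous normal graphs
which avoid the cut locus, and \eqref{large} holds.
\end{remark}

\begin{remark}
The full $C^3$ regularity of $\pom$ is used in Case 2 of the proof of Lemma \ref{sep}.
For the Dirichlet problem on uniformly convex domains, the corresponding assumption is optimal \cite{W}.
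We do not know whether it can be weakened here.
\end{remark}

\end{document}
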